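\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\dir}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\gr}{\mathsf{g}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Op}{O_{\prec}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{On the fluctuations of the mixing time\\ on the supercritical percolation cluster}
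\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the order and the limit law of the fluctuations of the mixing time of
simple random walk on the largest percolation cluster in $\{-n,\ldots,n\}^d$,
for every $d\ge2$ and $p_c(\Z^d)<p<1$. The mixing time fluctuates around a
deterministic value $\alpha n^2+\beta n+O(\log^Cn)$. The fluctuations have order
$n$ for $d=2$, order $\sqrt n$ for $d=3$, order $\sqrt{\log n}$ for $d=4$, and
order one for $d\ge5$.
\end{abstract}

\section{Introduction}

Benjamini and Mossel \cite{BM} showed that simple random walk on the largest
supercritical percolation cluster in a box of side $n$ mixes in time
$\Theta(n^2)$. Heat kernel bounds \cite{MR,Ba} and the quenched invariance
principle \cite{SS,BB,MP} came soon after. Chen, Croydon and Kumagai \cite{CCK}
extended the invariance principle to boxes, and deduced that the mixing time
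divided by $n^2$ converges almost surely; see also \cite{CHK}. To our knowledge
this is the most precise result on the mixing time so far. It gives no rate of
convergence.

Here we ask how much of the randomness of the cluster survives in the mixing
time. We answer this in all dimensions and throughout the supercritical phase,
and we obtain the term of order $n$ as well. The answer changes at dimension four.
Below it the fluctuations come from the bulk of the box. Above it they come from
the edges at bounded distance from the corners.

\subsection{Main results}

Consider bond percolation on $\Z^d$ with parameter $p$, and let $\C_d(n)$ be the
open cluster of the box $\{-n,\ldots,n\}^d$ with the most edges. We keep the
definitions of \cite{BM}. The walk jumps at rate one to a uniformly chosen
neighbor, its generator is $Q$, its law at time $t$ when started from $x$ is
$\pi_x^t$, and
\[
\tau_1=\inf\{t:\ \max_{x,y}d_V(\pi^t_x,\pi^t_y)\le e^{-1}\},
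\]
where $d_V$ is total variation distance. Put
\[
s_n=n\ \ (d=2),\qquad s_n=\sqrt n\ \ (d=3),\qquad
s_n=\sqrt{\log n}\ \ (d=4),\qquad s_n=1\ \ (d\ge5).
\]

\begin{Theorem}\label{thm:main}
Let $d\ge2$ and $p_c(\Z^d)<p<1$, and put $N=2^{d-1}$. There are constants
$\alpha>0$, $\beta$, $C$ and a deterministic sequence
\begin{equation}\label{eq:center}
t_n=\alpha n^2+\beta n+O(\log^Cn)
\end{equation}
such that
\begin{equation}\label{eq:limit}
\frac{\tau_1(\C_d(n))-t_n}{s_n}\ \longrightarrow\ \max(\Xi_1,\ldots,\Xi_N)
\end{equation}
in distribution, with convergence of the first two moments. The $\Xi_i$ have
mean zero, and:
\begin{itemize}
\item for $d=2,3$ they form a Gaussian vector with nonsingular covariance matrix;
\item for $d=4$ they are i.i.d.\ Gaussian with positive variance;
\item for $d\ge5$ they are i.i.d., and each is the average of two independent
copies of a non-constant random variable $W$.
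\end{itemize}
In particular, $\Var(\tau_1(\C_d(n)))/s_n^2$ has a positive finite limit.
\end{Theorem}

There is one $\Xi_i$ for each long diagonal of the box. The constant $\alpha$ is
the mixing time of a reflected Brownian motion in $[-1,1]^d$. The variable $W$,
constructed in Subsection \ref{sub:high}, measures the longest delay that the
walk can suffer by starting near a corner.

The proof needs homogenization estimates on the cluster which hold up to the
faces and corners of the box. In the whole space, a quantitative theory was
developed by Armstrong and Dario \cite{AD}, Dario \cite{Da}, and Dario and Gu
\cite{DG}. From it we use only Dario's bound on the corrector. For uniformly
elliptic coefficients, boundaries and corners are treated in
\cite{Ra,JRS,BFJR}, and Gaussian fluctuations in \cite{BSW,GM,Du}, among others.
We borrow several known ideas: the flux potential \cite{JKO}, the transfer of
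regularity from the homogenized equation \cite{AL}, cutoff functions built from
solutions \cite{CC}, variance bounds through the effect of single edges
\cite{GO}, and the stationary martingale approximation of Biskup, Salvi and Wolff
\cite{BSW}.

The rest of this section lists the facts that we use. Section \ref{sec:proofs}
proves Theorem \ref{thm:main}, and Section \ref{sec:remarks} says what remains
open.

\subsection{Background}\label{sub:back}

\noindent{\bf Notation.}
We translate the box to $\Lambda=\Lambda_L=\LL\cap[0,L]^d$, where
$\LL=(\Z+\frac12)^d$ and $L=2n+1$. Even values of $L$ are allowed too. Write
$\C=\C(\Lambda)$ for the largest cluster. If it is not unique, or has no edges,
all random variables defined from it are set to $0$. Let
$\one=(1,\ldots,1)$, $x_0=\frac12\one$, $\br x=1+|x|$ and
$B(x,\rho)=\{y\in\Lambda:|y-x|_\infty\le\rho\}$. Let $h(x)\ge\frac12$ be the
distance from $x$ to the boundary of $[0,L]^d$.

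Constants $c,C$ depend on $d$ and $p$, and $K$ denotes a power $\log^CL$. All three
may change from line to line. An event holds \emph{with overwhelming
probability} (w.o.p.) if its complement has probability $O(L^{-m})$ for every $m$.
We write $X\prec Y$, or $X=\Op(Y)$, if w.o.p.\ $|X|\le KY$, simultaneously for all
values of the free variables. The moments of our random variables are bounded by
powers of $L$, so such estimates pass to expectations and to $L^2$ norms.

Functions on $\Lambda$ are extended to $\LL$ by reflection in the faces of
$[0,L]^d$. We put $\nabla_ju(x)=u(x+e_j)-u(x)$ and
$\Delta=-\sum_j\nabla_j^*\nabla_j$, and $\nabla_eu$ is the increment along an
edge $e$. Let $\mu(x)$ be the degree of $x$ in $\C$, with $\mu=0$ off $\C$, and
\[
\dir(u,w)=\sum_{e\in\C}\nabla_eu\,\nabla_ew=-\sum_x\mu\,w\,Qu,\qquad
\dir_0(u,w)=\sum_{x\in\Lambda}\nabla u\cdot\nabla w .
\]
Summing first over hyperplanes parallel to a face gives
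\begin{equation}\label{eq:sums}
\sum_{y\in\Lambda}\frac{\br{x-y}^{-d}}{h(y)}\prec\frac1{h(x)},\qquad
\sum_{y\in\Lambda}\frac{\br{x-y}^{1-d}}{h(y)}\prec1 .
\end{equation}

\medskip\noindent{\bf Percolation.}
Let $\C_\infty$ be the infinite cluster. We use two standard estimates for
$p>p_c$; see \cite{PP} and \cite[Chapters 7 and 8]{Gr}. First, with probability at
least $1-Ce^{-cm}$, a cube of side $m$ has an open cluster which joins each pair of
opposite faces and contains every open path of the cube of diameter at least
$m/10$. Second, a given vertex lies in a finite cluster of diameter at least $m$
with probability at most $Ce^{-cm}$.

\begin{Proposition}\label{prop:geom}
W.o.p.\ $\C\subset\C_\infty$, and $\C$ is the only cluster of $\Lambda$ of diameter
at least $\log^2L$. Moreover, every vertex of $\Lambda$ is within distance $K$ of
$\C$, and any $x,y\in\C$ are joined by an open path in $B(x,|x-y|+K)$.
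\end{Proposition}

\begin{proof}
W.o.p.\ the first estimate applies to all cubes of side
$m=\lfloor\log^2L\rfloor$ in $\Lambda$. If two cubes differ by a unit shift, the
crossing cluster of one contains a long path in their intersection, so the two
crossing clusters meet. Hence all crossing clusters lie in one cluster of
$\Lambda$. Any open path of diameter at least $m/10$ begins with a piece of diameter
$\lceil m/10\rceil$ inside some cube, and this piece lies in the crossing cluster
of that cube. So all other clusters are small, and the required paths are found
by moving a cube from $x$ to $y$. The second estimate gives $\C\subset\C_\infty$.
\end{proof}

Thus w.o.p.\ membership in $\C$ is decided by the edges of $\Lambda$ within distance
$K$, and $\C$ agrees with $\C_\infty$ where $h>K$. We always extend a function $u$
from $\C$ to $\Lambda$ by letting $u(x)$ be its average over the vertices of $\C$
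nearest to $x$. Then
\begin{equation}\label{eq:ext}
\nabla u(x)\prec\max\{|\nabla_eu|:\ e\in\C,\ e\subset B(x,K)\}.
\end{equation}
It is therefore enough to prove gradient estimates on the edges of $\C$.

\medskip\noindent{\bf The corrector.}
There are harmonic functions $\psi_i=x_i+\chi_i$ on $\C_\infty$, $1\le i\le d$, with
$\chi_i$ sublinear. They are unique up to constants and have stationary
increments. Dario \cite[Theorem 1]{Da} proved that for some $s>0$ and all $x,y$,
\begin{equation}\label{eq:dario}
\E\exp\bigg[\bigg(\frac{|\chi(x)-\chi(y)|\,1_{\{x,y\in\C_\infty\}}}
{C\log^{1/2}(2+|x-y|)}\bigg)^s\bigg]\le2 .
\end{equation}
We extend $\psi$ from $\C_\infty$ to $\LL$ by the nearest vertex rule, and keep
$\chi=\psi-x$. Then $\nabla\psi$ has all moments, and on $[-CL,CL]^d$ both
$\nabla\psi$ and the oscillation of $\chi$ are $\Op(1)$. For a vector $b$ we write
$b\cdot\nabla\psi=\sum_ib_i\nabla\psi_i$.

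Let $a_j^\infty(x)$ indicate that $\{x,x+e_j\}$ is an edge of $\C_\infty$. By
symmetry $\E[a_j^\infty\nabla_j\psi_i]=\bar a\delta_{ij}$, where $\bar a$ is the
effective conductivity. It is positive \cite{BB,MP}. Let $\bar\mu$ be the expected
number of edges of $\C_\infty$ at a given vertex, and put $\kappa=\bar a/\bar\mu$.

\medskip\noindent{\bf Resolvents.}
Let $\Gamma$ be the curve of complex numbers at distance $1$ from $(-\infty,0]$.
Throughout, $\xi\in\Gamma$ and $\lambda=\xi/L^2$. The semigroup of the walk is
\begin{equation}\label{eq:contour}
P_t=\frac1{2\pi iL^2}\int_\Gamma e^{\xi t/L^2}(\lambda-Q)^{-1}\,d\xi .
\end{equation}
For $t\asymp L^2$ the part $|\xi|>\log^2L$ is smaller than any power of $L$. In
estimates with $\prec$ we therefore assume $|\xi|\le K$.

Let $\bar G_\lambda$ be the kernel of $(\bar\mu\lambda-\bar a\Delta)^{-1}$ on
$\Lambda$. For $\lambda=0$ we invert on functions of mean zero. Let $\gr_\xi$ be
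the Neumann kernel of $(\bar\mu\xi-\bar a\Delta)^{-1}$ on $[0,1]^d$. By reflection,
each is a sum of $2^d$ translation invariant kernels on a torus. The usual dyadic
decomposition of the Fourier multipliers gives, for $j\le3$,
\begin{equation}\label{eq:free}
\begin{gathered}
|\partial^j\gr_\xi(x,z)|\le C|\xi|^C|x-z|^{2-d-j},\qquad
\nabla^j\bar G_\lambda(x,z)\prec\br{x-z}^{2-d-j},\\
\nabla^j\bar G_\lambda(x,z)-L^{2-d-j}\partial^j\gr_\xi(x/L,z/L)\prec\br{x-z}^{1-d-j}
\qquad(x\ne z).
\end{gathered}
\end{equation}
The first bound has an extra logarithm when $d=2$ and $j=0$. The second holds for
$\lambda=0$ too. Finally, for $d=2,3,4$ the function $\gr_\xi(0,z)$ equals
$c\log(1/|z|)$, $c|z|^{-1}$, $c|z|^{-2}$ respectively, with $c>0$ independent of
$\xi$, up to an error. This error is $O(|\xi|^C)$ for $d=2,3$. For $d=4$ it is
$O(|\xi|^C|z|^{-1})$, with gradient $O(|\xi|^C|z|^{-2})$.

\section{Mixing times}\label{sec:proofs}

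\subsection{Brownian motion in the cube}

We begin by locating the worst starting points in the continuum. Let $k_s$ be the
Neumann heat kernel of $\kappa\Delta$ on $[0,1]^d$, and put
\[
\delta_s(x,y)=\frac12\int|k_s(x,z)-k_s(y,z)|\,dz,\qquad
\delta(s)=\delta_s(0,\one),\qquad w_s=k_s(0,\cdot)-k_s(\one,\cdot).
\]
For a corner $v\in\{0,1\}^d$ let $v^*=\one-v$.

\begin{Lemma}\label{lem:cube}
We have $\max_{x,y}\delta_s(x,y)=\delta(s)$ and $\delta'<0$. Define $T$ by
$\delta(T)=e^{-1}$, and put $\gamma=-\delta'(T)$, $\ff=\sgn w_T$ and
$H(x)=\int k_T(x,z)\ff(z)\,dz$. Then:
\begin{enumerate}
\item[(i)] $\delta_T(x,y)\le e^{-1}-c\min_v(|x-v|^2+|y-v^*|^2)$.
\item[(ii)] $H(\one-x)=-H(x)$, and $H(x)=e^{-1}-\gamma|x|^2/(2d\kappa)+O(|x|^4)$.
\item[(iii)] For $0<\epsilon<1$, the set $\{|w_T|\le\epsilon\}$ has volume at most
$C\epsilon\log(2/\epsilon)$, and the set
$\{z'\in[0,1]^{d-1}:\ff(\epsilon,z')\ne\ff(0,z')\}$ has volume at most $C\epsilon$.
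\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $s$, and let $q$ and $q^D$ be the Neumann and Dirichlet heat kernels on
$[0,1]$. Then $k_s(x,z)=\prod_iq(x_i,z_i)$,
$\partial_aq(a,b)=-\partial_bq^D(a,b)$, and $q^D(a,b)\asymp a(1-a)b(1-b)$. Hence
$\ell(b)=\log(q(0,b)/q(1,b))$ satisfies $\ell(1-b)=-\ell(b)$ and
$-\ell'(b)\asymp b(1-b)$. The function $w_s(z)$ has the sign and the order of
$\sum_i\ell(z_i)$.

For $b$ uniform, the density of $\ell(b)$ at $y$ is at most
$C(\ell(0)^2-y^2)^{-1/2}$. The convolution of two such densities has at worst a
logarithmic singularity, which gives the first part of (iii). For the second,
note that $|\ell(\epsilon)-\ell(0)|\le C\epsilon^2$, and that $\ell(z_2)$ falls in
an interval of this length with probability at most $C\epsilon$.

After reflections we may assume $x_i\le y_i$ for all $i$. By the Karlin--McGregor
theorem \cite{KM}, $q(x_i,b)/q(y_i,b)$ is non-increasing in $b$. So
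$A=\{k_s(x,\cdot)>k_s(y,\cdot)\}$ is a decreasing set. Its section in direction $i$
is an interval from $0$ to some $b$, which depends on the other coordinates $z'$.
For $F(x)=\int_Ak_s(x,z)\,dz$ we get
\begin{equation}\label{eq:hopf}
-\partial_iF(x)=\int q^D(x_i,b)\prod_{j\ne i}q(x_j,z_j)\,dz'
\ \ge\ c\,x_i(1-x_i)\int b(1-b)\,dz' .
\end{equation}
Therefore $\delta_s(x,y)=F(x)-F(y)\le F(0)-F(\one)\le\delta(s)$. Equality forces
$A=\{w_s>0\}$ almost everywhere. For this set the last integral in
(\ref{eq:hopf}) is positive, so equality forces $(x,y)=(0,\one)$. The integral stays
bounded below for $(x,y)$ near $(0,\one)$, and (i) follows by compactness.

Now take $A=\{w_s>0\}$. Then $F$ is even in each variable, is symmetric under
permutations, and satisfies $F(\one-x)=1-F(x)$. Since $w_s\ne0$ almost everywhere,
$\delta'(s)=2\kappa\Delta F(0)$, which is negative by (\ref{eq:hopf}). At $s=T$ we have
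$H=2F-1$, and (ii) follows.
\end{proof}

\subsection{Reduction to the corners}

In this subsection and the next three we derive the limit law (\ref{eq:limit})
from the following estimates. They are proved in Subsections \ref{sub:avg} and
\ref{sub:green}. Let $G_\lambda$ and $p_t$ be the kernels of $(\lambda-Q)^{-1}$ and
$P_t$ with respect to $\mu$.

\begin{Theorem}\label{thm:est}
Let $d\ge2$ and $p>p_c(\Z^d)$.
\begin{enumerate}
\item[(a)] With $r=\br{x-z}$, and gradients taken in $z$, we have
$G_\lambda(x,z)=\bar G_\lambda(x,z)+\Op(r^{1-d})$ and
\[
\nabla G_\lambda(x,z)=\nabla\bar G_\lambda(x,z)\cdot\nabla\psi(z)
+\Op\big(r^{-d}+r^{1-d}/h(z)\big).
\]
\item[(b)] For $t=sL^2$ with $s\asymp1$, and $j=0,1$,
\[
\bar\mu L^{d+2j}\,\partial_t^jp_t(x,z)=\partial_s^jk_s(x/L,z/L)+\Op(1/L).
\]
\item[(c)] Fix a deterministic $f$ on $\Lambda$ with $|f|\le C$. For all functions
$\phi$ on $\Lambda$,
\begin{equation}\label{eq:mass}
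\sum(\mu-\bar\mu)f\phi\prec\sum\big(|\nabla\phi|+|\phi|/L\big).
\end{equation}
The functions $u=(\lambda-Q)^{-1}f$ and $\bar u=(\lambda-\kappa\Delta)^{-1}f$ satisfy
\[
u=\bar u+\Op(L),\qquad
\nabla u=\nabla\bar u\cdot\nabla\psi+\Op(1+|\nabla\bar u|/h).
\]
\item[(d)] Let $L^{1/2}\le\rho\le L/2$. If $|u|\le\rho^2A$ and $|Qu|\le A$ on
$\C\cap[0,\rho]^d$, then $\nabla u(x)\prec\br xA$ for $x\in[0,\rho/8]^d$.
\end{enumerate}
\end{Theorem}

One function describes the walk near the corner $0$. Put
\[
U=U_L=(L^{-2}-Q)^{-1}f_L,\qquad
f_L(x)=\frac{1+\kappa\pi^2}{d\kappa\pi^2}\sum_i\cos\frac{\pi x_i}L .
\]
For an integer $1\le R\le L^{1/8}$, let $\nu_R$ be the uniform probability on
$\Lambda_R$, and put
\[
Z_L=\max U_L,\qquad Y_R=Y_{R,L}=Z_L-\nu_R(U_L).
\]
A star marks the corresponding object at the opposite corner. Call $u$ a
\emph{corner profile} if, on $\C\cap[0,L^{3/4}]^d$,
\[
u(x)=\text{const}-\frac{|x|^2}{2d\kappa}+\Op(L),\qquad Qu=-1+\Op(L^{-1/2}).
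\]

\begin{Lemma}\label{lem:profile}
The function $U$ is a corner profile, and
\begin{equation}\label{eq:growth}
U(x)\le U(x_0)-c|x|^2+\Op(\br x)\qquad(x\in\Lambda).
\end{equation}
Every corner profile $u$ satisfies
\begin{equation}\label{eq:profile}
u(x)-u(x_0)=U(x)-U(x_0)+\Op(\br x^2L^{-1/2})\qquad(|x|\le KL^{1/2}),
\end{equation}
and its maximum over these $x$ is $\nu_R(u)+Y_R+\Op(L^{-1/4})$. In particular,
\begin{equation}\label{eq:Y}
Y_{R,L'}-Y_{R,L}\prec L^{-1/4}\qquad(L\le L'\le2L).
\end{equation}
\end{Lemma}

\begin{proof}
Apply Theorem \ref{thm:est}(c) with $\xi=1$. Since $f_L$ is an eigenfunction of
$\Delta$,
\[
\bar U=\frac{L^2+O(1)}{d\kappa\pi^2}\sum_i\cos\frac{\pi x_i}L .
\]
As $QU=L^{-2}U-f_L$, Taylor's formula shows that $U$ is a corner profile.

Next sum the gradient estimate of (c) along a lattice path which follows the two
segments from $x_0$ to $\frac12|x|_\infty\one$ to $x$. On this path
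$|\nabla\bar U|\le C\br x$, $|\nabla^2\bar U|\le C$ and $\sum1/h\prec1$. Summing by
parts in the term with $\nabla\chi$ gives
$U(x)-U(x_0)=\bar U(x)-\bar U(x_0)+\Op(\br x)$, and so (\ref{eq:growth}).

Theorem \ref{thm:est}(d), applied to $u-U-\text{const}$ with $\rho=L^{3/4}$, gives
(\ref{eq:profile}). By (\ref{eq:growth}) and (\ref{eq:profile}), both maxima are
attained at points with $|x|\prec1$. This gives the formula for the maximum, as
$R^2L^{-1/2}\le L^{-1/4}$. Finally, w.o.p.\ $\C(\Lambda_{L'})$ and $\C(\Lambda_L)$ agree
on $[0,L/2]^d$, so $U_{L'}$ is a corner profile in $\Lambda_L$.
\end{proof}

For a corner $v$, let $d_v(t)$ be the maximum of $d_V(\pi_x^t,\pi_y^t)$ over
$x,y\in\C$ with $|x/L-v|\le\frac14$ and $|y/L-v^*|\le\frac14$. It is non-increasing
in $t$. Let $\tau^v=\inf\{t:d_v(t)\le e^{-1}\}$. These times all have the same law,
and $\tau^v=\tau^{v^*}$. We define
\[
t_n=\E\,\tau^0 .
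\]
Let $I$ be the interval $|t-TL^2|\le KL$, and let
$\NN=\{z\in\Lambda:|w_T(z/L)|\le K'/L\}$, where $K$ and then $K'$ are large enough
powers of $\log L$. By Lemma \ref{lem:cube}, $|\NN|\prec L^{d-1}$. Also $\NN$ is at
distance at least $cL$ from $0$ and $L\one$. Let $\Sg$ be the deterministic set of
functions $f:\Lambda\to[-1,1]$ with $f(z)=\ff(z/L)$ off $\NN$. It contains the
function $\bar f$ whose value at $z$ is the average of $\ff(\cdot/L)$ over the unit
cube centered at $z$. Put
\[
X_R(t)=\frac{L^2}\gamma\Big(\max_{f\in\Sg}\tfrac12(\nu_R-\nu_R^*)(P_tf)-e^{-1}\Big).
\]

\begin{Lemma}\label{lem:reduce}
W.o.p.\ $\tau_1=\max_v\tau^v$. Moreover $t_n\in I$, and for $t\in I$,
\begin{equation}\label{eq:reduce}
(1+\Op(1/L))(\tau^0-t)=X_R(t)+\tfrac12(Y_R+Y_R^*)+\Op(L^{-1/4}).
\end{equation}
\end{Lemma}

\begin{proof}
By Theorem \ref{thm:est}(b) and (\ref{eq:mass}),
$d_V(\pi_x^t,\pi_y^t)=\delta_{t/L^2}(x/L,y/L)+\Op(1/L)$ for $t\asymp L^2$. So w.o.p.\
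$\tau_1$ and all the $\tau^v$ lie in the middle half of $I$. By Lemma
\ref{lem:cube}(i), for $t\in I$ every maximizing pair is within $\Op(L^{1/2})$ of a
pair of opposite corners. This proves the first two claims.

For such a pair near $(0,L\one)$, part (b) gives
$\bar\mu L^d(p_t(x,z)-p_t(y,z))=w_T(z/L)+\Op(1/L)$, because $k_s(\cdot,z)$ has zero
gradient at the corners. Hence
\[
d_0(t)=\max\big\{\tfrac12(P_tf(x)-P_tf(y)):\ f\in\Sg,\ \
|x|,\,|y-L\one|\le KL^{1/2}\big\}.
\]
By (b), by (\ref{eq:mass}) for $\bar f$, and by the bound on $|\NN|$, all $f\in\Sg$ and
$t\in I$ satisfy
\[
P_tf(x)=H(x/L)+\Op(1/L),\qquad L^2QP_tf(x)=\kappa\Delta H(x/L)+\Op(1/L).
\]
By Lemma \ref{lem:cube}(ii), each function of $t$ in the maximum has derivative
$-\gamma L^{-2}(1+\Op(1/L))$ on $I$. So $\gamma^{-1}L^2(d_0(t)-e^{-1})$ equals the
left side of (\ref{eq:reduce}). Also $\gamma^{-1}L^2P_tf$ is a corner profile, and
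its negative is one at the opposite corner. By Lemma \ref{lem:profile}, the same
quantity equals the right side.
\end{proof}

Write $X^\circ=X-\E X$ and $X_R=X_R(t_n)$. Subtracting expectations in
(\ref{eq:reduce}) gives
\begin{equation}\label{eq:L2}
\big\|\tau^0-t_n-X_R^\circ-\tfrac12(Y_R+Y_R^*)^\circ\big\|_2
=o\big(1+\|\tau^0-t_n\|_2\big).
\end{equation}
We will use this with $R=R_L=\lceil\exp((\log\log L)^2)\rceil$. This grows faster
than any power of $\log L$, while every power of $\log R_L$ is $o(\sqrt{\log L})$.

\subsection{The effect of one edge}

For an edge $e$, let $\partial_eX$ be the value of $X$ with $e$ open minus its value
with $e$ closed. Primes will refer to the first configuration, and unprimed symbols
to the second. Since $0<p<1$, our estimates hold w.o.p.\ in both.

Let $m_e$ be twice the number of edges that $\C_\infty$ gains when $e$ is opened.
Let $c_e^{ij}=\nabla_e\psi_i\,\nabla_e\psi_j'$ if both ends of $e$ lie in
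$\C_\infty$ when $e$ is closed, and let $c_e^{ij}=0$ otherwise. The vectors
$\mathbf y_e=(m_e,(c_e^{ij})_{i,j})$ form a stationary field with all moments.

Let $\uu_\xi=(\xi-\kappa\Delta)^{-1}\ff$ on $[0,1]^d$. Put $\epsilon=R/L$, and let
$\gr^\epsilon_\xi(z)$ be the average of $\gr_\xi(x,z)-\gr_\xi(\one-x,z)$ over
$x\in[0,\epsilon]^d$. Define a real vector
$\Phi^\epsilon=(\Phi_0^\epsilon,(\Phi_{ij}^\epsilon)_{i,j})$ of functions on $[0,1]^d$ by
\[
\Phi^\epsilon_0=\frac1{4\pi i\gamma}\int_\Gamma e^{\xi T}(\ff-\xi\uu_\xi)\,
\gr^\epsilon_\xi\,d\xi,\qquad
\Phi^\epsilon_{ij}=-\frac1{4\pi i\gamma}\int_\Gamma e^{\xi T}\,\partial_i\uu_\xi\,
\partial_j\gr^\epsilon_\xi\,d\xi .
\]

\begin{Lemma}\label{lem:edge}
Let $e$ be an edge of $\Lambda$ with lower end $z$, and let
$r=R+\min(|z|,|z-L\one|)$. Then $\partial_e\nu_R(U)\prec r^{2-d}$,
$\partial_eX_R\prec r^{2-d}$, and
\begin{equation}\label{eq:edge}
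\partial_eX_R=L^{2-d}\,\mathbf y_e\cdot\Phi^\epsilon(z/L)
+\Op\Big(r^{2-d}\big(h(z)^{-1}+L^{-1/d}+1_{\{\operatorname{dist}(z,\NN)\le K\}}\big)\Big).
\end{equation}
\end{Lemma}

\begin{proof}
W.o.p.\ $\C\subset\C'$, and the two graphs differ only within distance $K$ of $e$.
Let $u=(\lambda-Q)^{-1}f$ and $u'=(\lambda-Q')^{-1}f$. If opening $e$ attaches a new
piece to $\C$, extend $u$ to this piece by its value at the end of $e$ in $\C$. Call
the resulting function on $\C'$ $\hat u$. We put $\nabla_e\hat u=0$ if $e\notin\C'$.
Testing the equations of $u$ and $u'$ against $G'_\lambda(x,\cdot)$ gives, for
$x\in\C'$,
\begin{equation}\label{eq:resolvent}
u'(x)-\hat u(x)=\sum_y(\mu'-\mu)(y)\,(f-\lambda\hat u)(y)\,G'_\lambda(x,y)
-\nabla_e\hat u\;\nabla_eG'_\lambda(x,\cdot).
\end{equation}
The last term vanishes unless both ends of $e$ lie in $\C$.

By Theorem \ref{thm:est}(a), the averages over $x\in\Lambda_R$ of $G'_\lambda$ and
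$\nabla G'_\lambda$ are $\Op(r^{2-d})$ and $\Op(r^{1-d})$ near $e$. Suppose that
$\lambda u\prec1$ and $\nabla u\prec r$ near $e$. The extensions of $\hat u$ and $u$ to
$\Lambda$ differ only near $e$. So $\nu_R(\hat u)-\nu_R(u)$ vanishes unless $r\prec R$,
and it is always $\Op(r^{1-d})$. Hence $\partial_e\nu_R(u)\prec r^{2-d}$. By Theorem
\ref{thm:est}(c) this applies to $U$.

Now let $f\in\Sg$ and $\bar u=(\lambda-\kappa\Delta)^{-1}\bar f$. Since $\bar f$ is a cell
average, (\ref{eq:free}) gives
\begin{equation}\label{eq:ubar}
\bar u(z)=L^2\uu_\xi(z/L)+\Op(L),\qquad
\nabla\bar u(z)=L\,\partial\uu_\xi(z/L)+\Op(1),\qquad \nabla^2\bar u\prec1 .
\end{equation}
These remain true if $z$ is moved by $\Op(1)$ on the right sides. By reflection,
the last bound gives $\nabla\bar u(z)\prec\min(\br z,\br{z-L\one})$. The difference
$f-\bar f$ is supported on $\NN$, and
$\sum_{y\in\NN}\br{z-y}^{1-d}\prec1+rL^{-1/d}$. So parts (a) and (c) give, near $e$,
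\[
\lambda u=\xi\uu_\xi(z/L)+\Op(L^{-1/d}),\qquad
\nabla u=L\,\partial\uu_\xi(z/L)\cdot\nabla\psi+\Op(r/h+rL^{-1/d}).
\]
In particular $\nabla u\prec r$. For $g'=\sum_x(\nu_R-\nu_R^*)(x)G'_\lambda(x,\cdot)$,
part (a) and (\ref{eq:free}) give
\[
g'=L^{2-d}\gr^\epsilon_\xi(z/L)+\Op(r^{1-d}),\qquad
\nabla g'=L^{1-d}\,\partial\gr^\epsilon_\xi(z/L)\cdot\nabla\psi'+\Op(r^{1-d}/h).
\]
Insert these four estimates in (\ref{eq:resolvent}) and integrate as in
(\ref{eq:contour}), using $t_n/L^2=T+\Op(1/L)$. If $h(z)>K$, then
$\sum(\mu'-\mu)=m_e$ and $\C$ agrees with $\C_\infty$ near $e$. If $h(z)\le K$, the error
term in (\ref{eq:edge}) covers all the terms. We find that $\partial_e$ of
$(2\gamma)^{-1}L^2(\nu_R-\nu_R^*)(P_{t_n}f)$ equals the right side of (\ref{eq:edge}),
and is $\Op(r^{2-d})$, uniformly in $f\in\Sg$. Such estimates pass to the maximum
over $f$.
\end{proof}

The Efron--Stein inequality $\Var X\le\sum_e\E(\partial_eX)^2$ now gives
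\begin{equation}\label{eq:ES}
\Var X_R+\Var\nu_R(U_L)\le KR^{4-d}\qquad(d\ge4).
\end{equation}
Combining this with (\ref{eq:Y}) for $R=\lfloor L^{1/8}\rfloor$, we obtain
\begin{equation}\label{eq:cauchy}
\|Z_{L'}^\circ-Z_L^\circ\|_2\le K\big(L^{-(d-4)/16}+L^{-1/4}\big)
\qquad(d\ge4,\ L\le L'\le2L).
\end{equation}

\subsection{Fluctuations for $d\ge5$}\label{sub:high}

\begin{proof}[Proof of (\ref{eq:limit}), $d\ge5$]
By (\ref{eq:cauchy}), $Z_L^\circ$ converges in $L^2$. We call the limit $W$. Take
$R=R_L$. By (\ref{eq:ES}), $X_R^\circ$ and $\nu_R(U_L)^\circ$ tend to $0$ in $L^2$, so
$Y_R^\circ$ may be replaced by $Z^\circ_{\lfloor L/3\rfloor}$. By (\ref{eq:L2}), up to
$o(1)$ in $L^2$, $\tau^v-t_n$ is the average of the copies of
$Z^\circ_{\lfloor L/3\rfloor}$ at the corners $v$ and $v^*$. The $2^d$ copies depend
on disjoint sets of edges. This proves (\ref{eq:limit}) with two moments.

It remains to show that $W$ is not constant. By Borel--Cantelli, almost surely
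our estimates hold for all large $L$. The clusters $\C(\Lambda_L)$ then increase to
an infinite graph $\C_+$, and agree with it on $[0,L/2]^d$. We claim that the
maximizers of $U_L$ stay in a finite random set. Let $|x|$ be large. If
$L\le|x|^2+1$, then (\ref{eq:growth}) gives $U_L(x)<U_L(x_0)$. For larger $L$, use
(\ref{eq:growth}) at the scale $\lceil|x|^2\rceil$, and then (\ref{eq:profile}) along
doubling scales up to $L$. This gives
$U_L(x)-U_L(x_0)\le-c|x|^2+|x|\log^C|x|<0$, and the claim follows.

By the ergodic theorem, almost surely some closed edge of the orthant joins
$\C_+$ to an isolated vertex. So there is a fixed edge $e=\{o,o'\}$ such that, with
positive probability, $o\in\C_+$ and $o'$ is isolated. On this event, apply
(\ref{eq:resolvent}) at a maximizer $x$ of $U_L$:
\[
\partial_eZ_L\ \ge\ \sum_{y\in\{o,o'\}}\big(f_L(y)-L^{-2}U_L(o)\big)\,G'_{L^{-2}}(x,y).
\]
The first factor tends to $1$. The second is at least
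$e^{-1}\int_0^1p'_t(x,y)\,dt$, which is bounded below because $x$ stays in a finite
set. Thus $\liminf\partial_eZ_L>0$ with positive probability. If $W$ were constant,
$\partial_eZ_L$ would tend to $0$ in $L^2$.
\end{proof}

\subsection{Fluctuations for $d\le4$}

\begin{proof}[Proof of (\ref{eq:limit}), $d\le4$]
Take $R=R_L$. We first show that $\|Y_R^\circ\|_2=o(s_n)$. For $d\le3$ it is enough
that $Y_R\prec R^2$. Let $d=4$ and $M=R^8$. Summing (\ref{eq:Y}) over doubling scales
gives $\|Y_{R,L}-Y_{R,M}\|_2\le C$. Summing (\ref{eq:cauchy}) up to the scale $M$, and
using (\ref{eq:ES}) at that scale, gives
$\|Y_{R,M}^\circ\|_2\le\log^CM=o(\sqrt{\log L})$.

We turn to $X_R$. As in \cite{BSW}, order the edges $\{z,z+e_j\}$ of $\LL$
lexicographically in $(z,j)$. Let $\mathcal A_e$ be generated by the edges before $e$,
and let $\omega_e$ indicate that $e$ is open. Then
\[
X_R^\circ=\sum_{e\subset\Lambda}(\omega_e-p)\,\E[\partial_eX_R\mid\mathcal A_e].
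\]
The vectors $\mathbf z_e=(\omega_e-p)\E[\mathbf y_e\mid\mathcal A_e]$ are stationary
martingale differences with all moments. By orthogonality and (\ref{eq:edge}),
\[
\Big\|X_R^\circ-L^{2-d}\sum_{e\subset\Lambda}\mathbf z_e\cdot\Phi^\epsilon(z/L)\Big\|_2^2
\le K\Big(\sum_zr^{4-2d}\big(h^{-2}+L^{-2/d}\big)+L^{3-d}\Big).
\]
The sum of $r^{4-2d}h^{-2}$ is $O(L)$, $O(\log L)$ and $O(1/R)$ for $d=2,3,4$. So the
right side is $o(s_n^2)$.

The same approximation holds along every diagonal $\{v,v^*\}$, with the same
$\mathbf z_e$, and with the function $\Phi^{v,\epsilon}$ defined from that diagonal.
Choose one corner $v$ from each diagonal, and real numbers $\theta_v$, not all zero.
Put $\mathbf w_e=s_n^{-1}L^{2-d}\sum_v\theta_v\Phi^{v,\epsilon}(z/L)$. We show that
$\sum_e\mathbf z_e\cdot\mathbf w_e$ has a Gaussian limit with positive variance.

Since $\ff=1$ near $0$, the function $\uu_\xi$ is smooth and even there, with bounds
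polynomial in $|\xi|$. Also
\[
\frac1{2\pi i}\int_\Gamma e^{\xi T}(1-\xi\uu_\xi(0))\,d\xi=-\kappa\Delta H(0)=\gamma .
\]
The properties of $\gr_\xi$ in Subsection \ref{sub:back} therefore give the
following. Away from $0$ and $\one$, the function $\Phi^\epsilon$ is bounded, is
continuous off $\{w_T=0\}$, and converges uniformly to $\Phi^0$. Near $0$ it is
$O((\epsilon+|z|)^{2-d})$, with a logarithm for $d=2$, and $\Phi_0^0$ is unbounded.
For $d=4$ and $|z|\ge C\epsilon$ near $0$,
\[
\Phi^\epsilon(z)=|z|^{-2}\big(\Omega(z/|z|)+O(|z|+\epsilon/|z|)\big),
\]
where $\Omega$ is continuous and $\Omega_0$ is a positive constant. The behavior near
$\one$ is symmetric. It follows that $\sum|\mathbf w_e|^2\le C$ and
$\max|\mathbf w_e|\to0$.

Consider an edge $e=\{z,z+e_d\}$. All other edges at $z$ come before $e$, and with
positive probability they are all closed. On that event $c_e^{ij}=0$, while
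$m_e=2$ with positive probability. Hence, for every vector $\mathbf w$,
\begin{equation}\label{eq:nondeg}
\E(\mathbf z_e\cdot\mathbf w)^2\ge c\,w_0^2 .
\end{equation}
For $d\le3$ the singularities of $\Phi^0$ are square integrable, so
$\sum_e\E(\mathbf z_e\cdot\mathbf w_e)^2$ converges as a Riemann sum. By
(\ref{eq:nondeg}) the limit is at least $c\int(\sum_v\theta_v\Phi_0^{v,0})^2$. This is
positive, because $\Phi_0^{v,0}$ is unbounded exactly at $v$ and $v^*$. For $d=4$, the
vertices at distance between $R$ and $cL$ from a corner contribute a constant times
$\log(L/R)/s_n^2+o(1)$, while products of terms from different diagonals contribute
$O(s_n^{-2})$. The limit is then $c\sum_v\theta_v^2$, and $c>0$ by (\ref{eq:nondeg}).

The product measure is mixing, so the covariance of $\mathbf z_e\otimes\mathbf z_e$ and
$\mathbf z_{e'}\otimes\mathbf z_{e'}$ tends to $0$ with the distance between $e$ and
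$e'$. With the two bounds on $\mathbf w_e$, this shows that the variance of
$\sum_e(\mathbf z_e\cdot\mathbf w_e)^2$ tends to $0$. Also
$\sum_e\E(\mathbf z_e\cdot\mathbf w_e)^4\to0$. The martingale central limit theorem
\cite{Mc} says that a martingale is asymptotically Gaussian if its largest increment
tends to $0$ in $L^2$ and the sum of its squared increments tends to a constant in
probability. So it applies here. The fourth moments are bounded, by Burkholder's
inequality. Now (\ref{eq:L2}) and Lemma \ref{lem:reduce} give (\ref{eq:limit}) with two
moments.
\end{proof}

\subsection{Averaging}\label{sub:avg}

We now start the proof of Theorem \ref{thm:est}. The aim of this subsection is to
compare $\dir$ with $\bar a\dir_0$.

\begin{Lemma}\label{lem:haar}
Let $B_0$ be a cube of side $\rho=2^m\le CL$. Suppose that $|\sum_BF|\le r^{d-1}$ for
each dyadic subcube $B$, where $r$ is its side. Then for all $\phi$,
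\[
\sum_{B_0}F\phi\prec\sum_{B_0}\big(|\nabla\phi|+|\phi|/\rho\big).
\]
\end{Lemma}

\begin{proof}
Let $\phi_B$ be the average over $B$, and let $B'$ run over the $2^d$ children of $B$.
Then
\[
\sum_{B_0}F\phi=\phi_{B_0}\sum_{B_0}F+\sum_B\sum_{B'}(\phi_{B'}-\phi_B)\sum_{B'}F .
\]
The $\ell^1$ Poincar\'e inequality gives
$|\phi_{B'}-\phi_B|\le Cr^{1-d}\sum_B|\nabla\phi|$, and there are $m$ generations.
\end{proof}

\begin{proof}[Proof of (\ref{eq:mass})]
By Proposition \ref{prop:geom}, w.o.p.\ $\mu$ equals a bounded field with range of
dependence $K$. Where $h>K$, its mean is $\bar\mu$ up to a negligible error.
Hoeffding's inequality, applied on sublattices, gives
$\sum_{B\cap\Lambda}(\mu-\bar\mu)f\prec r^{d/2}+r^{d-1}$ for cubes $B$ of side $r$. Now
use Lemma \ref{lem:haar}.
\end{proof}

Let $F_{ij}=a_j^\infty\nabla_j\psi_i-\bar a\delta_{ij}$ be the centered flux.
Harmonicity of $\psi_i$ means that $\sum_j\nabla_j^*F_{ij}=0$ on $\LL$. Estimates
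of the next kind appear in \cite{DG}. We give a short derivation from
(\ref{eq:dario}).

\begin{Lemma}\label{lem:flux}
For cubes $B\subset[-CL,CL]^d$ whose side $r$ is a power of $2$, we have
$\sum_BF_{ij}\prec r^{d-1}$.
\end{Lemma}

\begin{proof}
Let $\psi_i^B$ minimize the energy on the open edges of $B$, among functions equal to
$x_i$ on the inner boundary $\partial B$. Let $J(B)$ be the sum of
$\nabla_e\psi_i^B\nabla_e\psi_j^B$ over these edges. It depends only on the edges of $B$.

By the maximum principle, $\psi^B-\psi$ has oscillation $\Op(1)$ on $\C_\infty\cap B$.
Finite clusters have diameter $\Op(1)$. So $\nabla_e\psi^B\prec1$ on all open edges.
Finite clusters contribute to $J(B)$ only if they meet $\partial B$, and so they
contribute $\Op(r^{d-1})$. With sums over the edges of $\C_\infty$ in $B$,
\[
\sum\nabla_e\psi_i\,\nabla_ex_j=\sum\nabla_e\psi_i\,\nabla_e\psi_j^B
=\sum\nabla_e\psi_i^B\,\nabla_e\psi_j^B+\Op(r^{d-1}).
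\]
The first equality holds because $\psi_i$ is harmonic and $x_j-\psi_j^B$ vanishes on
$\partial B$. The second holds because $\psi_j^B$ is harmonic off $\partial B$, while
$\psi_i-\psi_i^B=\chi_i$ on $\partial B$. Thus
$\sum_BF_{ij}=J(B)-\bar a\delta_{ij}|B|+\Op(r^{d-1})$. Taking expectations, we get
\[
\sum_BF_{ij}=J(B)^\circ+\Op(r^{d-1}).
\]
The left side is additive in $B$, so $J(B)^\circ-\sum_{B'}J(B')^\circ\prec r^{d-1}$. Now
$J(B)^\circ$ is the sum of these differences over all dyadic subcubes. Those from
subcubes of a given side $r'$ are centered and independent. By truncation and
Hoeffding's inequality, their sum is $\Op((r/r')^{d/2}r'^{\,d-1})$. This is
$\Op(r^{d-1})$, since $d\ge2$.
\end{proof}

Fix an integer $M$ with $L\le M\le4L$. Let $\chi^M(x)$ be $\chi(x)$ minus the average
of $\chi$ over $x+[-M,M]^d$. This field is stationary, $\chi^M\prec1$, and
$\nabla\chi^M-\nabla\chi\prec1/M$. For $u$ on $\C$ and $\phi$ on $\Lambda$, put
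\[
\tilde\phi=\phi+\chi^M\cdot\nabla\phi,\qquad
\T(u,\phi)=\dir(u,\tilde\phi)-\bar a\,\dir_0(u,\phi),\qquad
\D\phi=|\nabla^2\phi|+|\nabla\phi|/h .
\]
Here $|\nabla^2\phi|(x)$ is the largest second difference based within distance $1$ of
$x$. On the edges of $\C$ we have
$\nabla\tilde\phi=\nabla\phi\cdot\nabla\psi+\Op(\D\phi)$.

\begin{Lemma}\label{lem:T}
W.o.p., for all $u$ and $\phi$, $\T(u,\phi)$ is a sum of boundedly many terms of the
forms
\[
\sum_xA(x)\nabla_ju(x')\nabla_k\nabla_i\phi(x),\qquad
\frac1M\sum_xA(x)\nabla_ju(x)\nabla_i\phi(x),\qquad
\sum_{h(x)\le K}b(x)\nabla_ju(x)\nabla_i\phi(x),
\]
where $x'\in\{x,x+e_k\}$ and $A,b\prec1$. Where $h>K$, each $A$ agrees with a
stationary field. Near a face, and farther than $K$ from the other faces, each $b$
agrees with a field that is stationary along that face. The rules defining these
fields depend on $M$ but not on $L$. In particular,
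\begin{equation}\label{eq:T}
\T(u,\phi)\prec\sum|\nabla u|\,\D\phi .
\end{equation}
\end{Lemma}

\begin{proof}
Let $a_j(x)$ indicate that $\{x,x+e_j\}$ is an edge of $\C$. By the product rule,
$\T(u,\phi)$ is the sum over $x\in\Lambda$ and $i,j$ of
\[
\Big[F_{ij}+a_j^\infty\nabla_j(\chi_i^M-\chi_i)
+(a_j-a_j^\infty)(\delta_{ij}+\nabla_j\chi_i^M)\Big]\nabla_ju\,\nabla_i\phi
+a_j\,\chi_i^M(x+e_j)\,\nabla_ju\,\nabla_j\nabla_i\phi .
\]
By Proposition \ref{prop:geom}, all terms except the one with $F_{ij}$ have the
required form.

Let $N^M$ be the fundamental solution of $-\Delta$ on $\Z^d$, multiplied by a smooth
cutoff at scale $M$. Then $-\Delta N^M=\delta_0-\eta^M$, where
$\nabla^j\eta^M\prec M^{-d-j}$ for $j=0,1$. Put $S_{ij}=N^M*F_{ij}$ and
$\sigma_{ikj}=\nabla_kS_{ij}-\nabla_jS_{ik}$. Since $\sum_k\nabla_k^*S_{ik}=0$,
\[
F_{ij}=\sum_k\nabla_k^*\sigma_{ikj}+\eta^M*F_{ij}.
\]
These fields are stationary. Lemmas \ref{lem:haar} and \ref{lem:flux} give
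$\sigma\prec1$ and $\eta^M*F\prec1/M$. So $\eta^M*F$ yields terms of the second form.
Put $\zeta_i=1_\Lambda\nabla_i\phi$ and sum by parts on $\LL$. Since $\sigma_{ikj}$ is
antisymmetric in $j,k$, the second differences of $u$ cancel, and
\[
\sum_{x,j,k}\nabla_k^*\sigma_{ikj}\,\nabla_ju\;\zeta_i
=\sum_{x,j,k}\sigma_{ikj}(x)\,\nabla_ju(x+e_k)\,\nabla_k\zeta_i(x).
\]
The terms with both $x$ and $x+e_k$ in $\Lambda$ have the first form. Those with just
one of them in $\Lambda$ have the third form, since $u$ is extended by reflection.
\end{proof}

\subsection{Green functions up to the boundary}\label{sub:green}

Let $\Pi$ be the projection onto constants in $L^2(\mu)$. Let $\G$ be the inverse of
$-Q$ on functions of mean zero, with $\G\Pi=0$, and let $G_0$ be its kernel with
respect to $\mu$. The following lemma is the main step.

\begin{Lemma}\label{lem:green}
For $i,j\in\{0,1\}$ we have
$\nabla_x^i\nabla_z^jG_\lambda(x,z)\prec\br{x-z}^{2-d-i-j}$, and the same holds for $G_0$.
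Also $\partial_t^jp_t\prec L^{-d-2j}$ for $t\asymp L^2$.
\end{Lemma}

\begin{proof}
Let $e=\{z,z'\}$ be an edge of $\C$, and let $g=G_0(z',\cdot)-G_0(z,\cdot)$. Then
$\dir(g,w)=\nabla_ew$ for all $w$, and so $\dir(g,g)\le1$. We first prove
\begin{equation}\label{eq:dipole}
\nabla g(x)\prec\br{x-z}^{-d}.
\end{equation}
For this argument, fix $K$ to be a power of $\log L$ which dominates the constants
below. These do not depend on the scales $\ell$ and $\rho$, which we choose as
$\rho=(4K)^{2d+4}$ and $\ell=\rho/(4K)$. Put
\[
E(x)=\Big(\rho^{-d}\sum_{B(x,\rho)}|\nabla g|^2\Big)^{1/2},\qquad
m(x)=(\rho+|x-z|)^{-d},\qquad \Theta=\max_\Lambda E/m .
\]
Let $V=\eta*g$, where $\eta$ is a smooth probability density of radius $\ell$. Then
$\nabla_iV(x)=\bar a\dir_0(g,\phi)$, where
$\phi=\sum_y\eta(x-y)(\bar G_0(y+e_i,\cdot)-\bar G_0(y,\cdot))$. By (\ref{eq:free}),
$\nabla^j\phi(y)\prec(\ell+|x-y|)^{1-d-j}$ for $j=1,2$. Hence
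\[
\D\phi(y)\prec(\rho/\ell)^{d+1}(\rho+|x-y|)^{-d}\big(\rho^{-1}+h(y)^{-1}\big).
\]
The mean square of the last factor over any box $B(y,\rho)$ is at most $C/\rho$.
Also $\sum_y(\rho+|x-y|)^{-d}m(y)\le C\log L\cdot m(x)$. Now write
$\nabla_iV(x)=\nabla_e\tilde\phi-\T(g,\phi)$, and use (\ref{eq:T}) with
Cauchy--Schwarz on boxes of size $\rho$. This gives
\[
|\nabla V(x)|\le K(\rho/\ell)^{d+1}\big(1+\rho^{-1/2}\Theta\big)\,m(x).
\]
If $z\notin B(x,10\rho)$, then $g$ is harmonic on $\C\cap B(x,5\rho)$. Caccioppoli's
inequality and (\ref{eq:ext}) then bound $E(x)$ by $\Op(1/\rho)$ times the root mean
square of $g-V(x)$ on $B(x,4\rho)$. On this box the root mean square of $g-V$ is at most
$C\ell\,\Theta\,m(x)$, and $|V-V(x)|\le C\rho\max|\nabla V|$. If $z\in B(x,10\rho)$, we
use $\dir(g,g)\le1$ instead. Altogether,
\[
\Theta\le K\rho^d+K\frac\ell\rho\,\Theta+K(\rho/\ell)^{d+1}\big(1+\rho^{-1/2}\Theta\big).
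\]
The coefficient of $\Theta$ on the right is $\frac12$. So $\Theta\prec1$, which proves
(\ref{eq:dipole}).

For $r\le L/8$ the sets $B(z,2r)\setminus B(z,r)$ are connected, with graph diameter
$O(r)$. The same holds for $\Lambda\setminus B(z,L/8)$, with $r=L$. Sum
(\ref{eq:dipole}) along paths in these sets, and use $\Pi g=0$. This gives
$g(x)\prec\br{x-z}^{1-d}$. Repeating the argument in the other variable gives
$G_0(x,z)\prec\br{x-z}^{2-d}$.

Finally, we use the identities
\begin{gather*}
(\lambda-Q)^{-1}=\lambda^{-1}\Pi+\sum_{k=1}^{2d}(-\lambda)^{k-1}\G^k
+\lambda^{2d}\,\G^d(\lambda-Q)^{-1}\G^d,\\
\partial_t^j(P_t-\Pi)=\G^d\,Q^{2d+j}P_t\,\G^d .
\end{gather*}
Convolving the bounds for $G_0$ shows that the kernel of $\lambda^{k-1}\G^k$ satisfies
the same bounds. It also shows that the kernel of $\G^d$ is $\Op(L^d)$, with gradient
$\Op(L^{d-1})$. On $L^2(\mu)$ we have $\|(\lambda-Q)^{-1}\|\le L^2$ and
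$\|Q^{2d+j}P_t\|\le Ct^{-2d-j}$. Cauchy--Schwarz completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
(a) Let $g=G_\lambda(z,\cdot)$ with $z\in\C$, and let $\phi=\bar G_\lambda(x,\cdot)$.
Test the equation of $g$ against $\tilde\phi$, and that of $\phi$ against $g$.
Subtracting,
\[
\tilde\phi(z)-g(x)=\T(g,\phi)+\lambda\sum g\,(\mu\tilde\phi-\bar\mu\phi).
\]
By (\ref{eq:T}), (\ref{eq:mass}) and (\ref{eq:free}), the right side is $\Op$ of
\[
\sum_y\big(|\nabla g(y)|+|g(y)|/L\big)\big(\br{x-y}^{-d}+\br{x-y}^{1-d}/h(y)\big).
\]
By Lemma \ref{lem:green} the first factor is $\Op(\br{z-y}^{1-d})$. The identity is
linear, so we may also take its increment along an edge at $z$. The first factor then
becomes $\Op(\br{z-y}^{-d})$. In both cases, split the sum according to which of $x,z$
is nearer to $y$, and use (\ref{eq:sums}).

\smallskip
(b) Let $\bar p_t$ be the kernel of $e^{t\kappa\Delta}$ on $\Lambda$ with respect to
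$\bar\mu$. The cosine series shows that $\bar p_t$ satisfies (b), even with error
$O(L^{-2})$. By (a) and (\ref{eq:contour}),
$\sum_z|\partial_t^j(p_t-\bar p_t)(x,z)|\prec L^{-1-2j}$. In matrix notation,
\[
p_{2t}-\bar p_{2t}=(p_t-\bar p_t)\,\mu\,p_t+\bar p_t\,\mu\,(p_t-\bar p_t)
+\bar p_t\,(\mu-\bar\mu)\,\bar p_t .
\]
By Lemma \ref{lem:green} and (\ref{eq:mass}), each term is $\Op(L^{-d-1})$, and its time
derivative is $\Op(L^{-d-3})$.

\smallskip
Before (c) and (d) we construct coordinates adapted to the box. The \emph{lift} of a
function $\phi$ on $\Lambda$ is the function $u$ on $\C$, unique up to a constant, with
$\dir(w,u)=\bar a\dir_0(w,\phi)$ for all $w$ on $\C$. Taking for $w$ the function $g$ of
(\ref{eq:dipole}), we get
\begin{equation}\label{eq:lift}
\nabla_e(u-\tilde\phi)=-\T(g,\phi)\prec\sum_y\br{z-y}^{-d}\,\D\phi(y)\qquad(z\in e\in\C).
\end{equation}
Let $\Psi_i$ be the lift of $x_i$. Since $\D x_i\le C/h$, (\ref{eq:lift}) and
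(\ref{eq:sums}) give the first estimate in
\begin{equation}\label{eq:Psi}
\nabla\Psi=\nabla\psi+\Op(1/h),\qquad \Psi(x)=x+\Op(1).
\end{equation}
The second follows, for a suitable additive constant, by summing along segments to the
center of the box. Also $\dir_0(w,x_i)$ involves $w$ only on the two faces orthogonal to
$e_i$. So $Q\Psi_i=0$ where $K<x_i<L-K$.

Any function $u$ on $\C$ is the lift of the solution $u^\flat$ of
$\bar a\Delta u^\flat=\mu Qu$ on $\Lambda$. By (\ref{eq:free}),
$\nabla^2u^\flat\prec\|Qu\|_\infty$. By reflection,
$\nabla u^\flat(x)\prec\br x\|Qu\|_\infty$. Fix $x$, and apply (\ref{eq:lift}) to
$\phi(y)=u^\flat(y)-\nabla u^\flat(x)\cdot y$. It has
$\D\phi(y)\prec(1+\br{x-y}/h(y))\|Qu\|_\infty$. So (\ref{eq:sums}) gives
\begin{equation}\label{eq:twoscale}
\nabla u(x)=\nabla u^\flat(x)\cdot\nabla\Psi(x)+\Op(\|Qu\|_\infty),
\qquad\text{and hence}\qquad \nabla u(x)\prec\br x\,\|Qu\|_\infty .
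\end{equation}

(c) We have $u-\bar u=(G_\lambda-\bar G_\lambda)\mu f+\bar G_\lambda(\mu-\bar\mu)f\prec L$,
by (a) and (\ref{eq:mass}). So $Qu=\lambda u-f\prec1$. Moreover,
\[
-\bar a\Delta(u^\flat-\bar u)=(\mu-\bar\mu)f-\lambda(\mu-\bar\mu)\bar u-\lambda\mu(u-\bar u).
\]
Test this against $\nabla_x\bar G_0(x,\cdot)$. Using (\ref{eq:mass}) for $f$ and for $1$,
with $\bar u\prec L^2$ and $\nabla\bar u\prec L$, we get $\nabla(u^\flat-\bar u)\prec1$.
Thus
\begin{equation}\label{eq:twoscale2}
\nabla u=\nabla\bar u\cdot\nabla\Psi+\Op(1),
\end{equation}
and (c) follows from (\ref{eq:Psi}).

\smallskip
(d) We first show that for $\rho\ge K$ and any $x\in\Lambda$,
\begin{equation}\label{eq:lip}
|u|\le\rho^2A\ \text{ and }\ |Qu|\le A\ \text{ on }\C\cap B(x,\rho)
\quad\Longrightarrow\quad\nabla u(x)\prec\rho A .
\end{equation}
Let $\zeta$ be a cutoff with $\zeta=1$ on $B(x,\rho/4)$, $\zeta=0$ off $B(x,\rho/2)$ and
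$|\nabla\zeta|\le C/\rho$. Let $e$ be an edge of $\C$ near $x$, and let $g$ be as in
(\ref{eq:dipole}). Then $\nabla_eu=\dir(g,\zeta u)$. We have $\dir(\zeta g,u)\prec\rho A$.
The difference $\dir(g,\zeta u)-\dir(\zeta g,u)$ is at most a sum of
$C|\nabla\zeta|(|u||\nabla g|+|g||\nabla u|)$ over the edges of $\C$. Where
$\nabla\zeta\ne0$ we have $g\prec\rho^{1-d}$ and $\nabla g\prec\rho^{-d}$, and
Caccioppoli's inequality gives $\sum|\nabla u|\le C\rho^{d+1}A$. This proves
(\ref{eq:lip}).

Now let $u$ be as in (d). Put $\zeta=\prod_i\theta(\Psi_i/\rho)$, where $\theta$ is
smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. We have
$Q\Psi_i=0$ wherever $\theta'(\Psi_i/\rho)\ne0$. So Taylor's formula and (\ref{eq:Psi})
give $\nabla\zeta\prec\rho^{-1}$ and $Q\zeta\prec\rho^{-2}$. With (\ref{eq:lip}), it
follows that $Q(\zeta u)\prec A$ on all of $\C$. Apply (\ref{eq:twoscale}) to $\zeta u$.
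\end{proof}

\subsection{The centering}

It remains to prove (\ref{eq:center}). We show that $\E\tau^0$ is close to a
polynomial in $L$ on each range $M/4\le L\le M$, and then match the ranges. This
avoids computing any coefficient.

Take $R=1$ and $t=TL^2$ in (\ref{eq:reduce}). By (\ref{eq:growth}), $Y_1\prec1$. By
Theorem \ref{thm:est}(b), $p_t(x_0,\cdot)-p_t(x_0^*,\cdot)\prec L^{-d-1}$ on $\NN$. So
replacing the maximum over $\Sg$ by the value at $\bar f$ changes $X_1(t)$ by $\Op(1)$.
By the symmetry between the two corners,
\begin{equation}\label{eq:mean}
\E\tau^0=TL^2+\gamma^{-1}L^2\big(\E\,P_{TL^2}\bar f(x_0)-e^{-1}\big)+O(K).
\end{equation}

\begin{Lemma}\label{lem:mean}
Let $u=(\lambda-Q)^{-1}\bar f$ and $\bar u=(\lambda-\kappa\Delta)^{-1}\bar f$. There are
numbers $c_1,c_2=O(K)$, depending only on $M$ and, continuously, on $\xi$, such that for
$M/4\le L\le M$,
\[
\E u(x_0)=\bar u(x_0)+c_1L+c_2L^2/M+O(K).
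\]
\end{Lemma}

\begin{proof}
In this proof $K$ is a power of $\log M$. Let $\phi=\bar G_\lambda(x_0,\cdot)$. Testing
the equation of $u$ against $\tilde\phi$, and that of $\phi$ against $u$, gives
\begin{equation}\label{eq:exact}
u(x_0)=\bar u(x_0)+\sum(\bar f-\lambda u)\big[(\mu-\bar\mu)\phi+\mu\,\chi^M\cdot\nabla\phi\big]
-\T(u,\phi).
\end{equation}
Recall that $\nabla^j\phi(x)\prec\br x^{2-d-j}$ and $\nabla\bar u(x)\prec\br x$.

We first replace $u$ by stationary fields times deterministic functions. By Theorem
\ref{thm:est}(c), $u=\bar u+\chi^M\cdot\nabla\bar u+w$ with $w\prec L$ and
$\nabla w\prec L/h$. By (\ref{eq:mass}) and (\ref{eq:sums}), $w$ contributes $\Op(1)$ to
the sum in (\ref{eq:exact}). So does the term with two factors $\chi^M$.

Expand $\T(u,\phi)$ by Lemma \ref{lem:T}. In the terms of the first two forms, replace
$\nabla u$ by $\nabla\bar u\cdot\nabla\psi$. The error is
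$\Op(\sum\br x^{1-d}/h)=\Op(1)$. In the terms of the third form, replace $\nabla u$ by
$\nabla\bar u\cdot\nabla\Psi$. By (\ref{eq:twoscale2}) the error is
$\Op(\sum_{h\le K}\br x^{1-d})=\Op(1)$.

The field $\nabla\Psi$ still depends on $L$. Let $x$ be within $K$ of a face, and let
$h_2(x)$ be its distance to the other faces. Consider the cube of side $2M+1$ which
lies on the same side of this face as $\Lambda$, and has one of its own faces centered
at the projection of $x$ onto this face. Let $\Psi^{(x)}$ be the coordinates
(\ref{eq:Psi}) of that cube. If $h_2(x)>K$, the two largest clusters agree on
$B(x,h_2(x)/2)$. There $\Psi-\Psi^{(x)}$ is harmonic, with oscillation $\Op(1)$. So
(\ref{eq:lip}) gives
\[
\nabla\Psi(x)=\nabla\Psi^{(x)}(x)+\Op(1/h_2(x)),
\]
and this is trivial if $h_2(x)\le K$. The replacement costs
$\Op(\sum_{h\le K}\br x^{2-d}/h_2)=\Op(1)$. The field $\nabla\Psi^{(x)}(x)$ is
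stationary along the face, and its definition does not involve $L$.

Now take expectations. The mean of $\mu-\bar\mu$ is negligible where $h>K$, and near a
single face it depends only on the distance to that face. In all other sums over
$\Lambda$, the points with $h\le K$ contribute $O(K)$. In the sums over
$\{h\le K\}$, the points with $h_2\le K$ contribute $O(K)$. Therefore, up to $O(K)$,
the difference $\E u(x_0)-\bar u(x_0)$ is a linear combination of the components of
\begin{gather*}
\sum_\Lambda(\bar f-\lambda\bar u)\nabla\phi,\qquad
\lambda\sum_\Lambda\phi\,\nabla\bar u,\qquad
\sum_\Lambda\nabla\bar u\otimes\nabla^2\phi,\qquad
\frac1M\sum_\Lambda\nabla\bar u\otimes\nabla\phi,\\
\sum_S(\bar f-\lambda\bar u)\phi,\qquad \sum_S\nabla\bar u\otimes\nabla\phi .
\end{gather*}
Here $S$ runs over the layers of $\Lambda$ parallel to a face and within $K$ of it. The
coefficients are $O(K)$ and do not depend on $L$.

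By (\ref{eq:free}) and (\ref{eq:ubar}), each sum may be replaced, with error $O(K)$, by
the corresponding integral of $\ff$, $\uu_\xi$ and $\gr_\xi(0,\cdot)$ over the cube or
over a face. Indeed, the pointwise errors are $\Op(\br x^{-d})$ in the first line and
$\Op(\br x^{1-d})$ in the second. The factor $\ff$ is moved from a layer to the face by
Lemma \ref{lem:cube}(iii). By scaling, the fourth integral is a constant times $L^2/M$,
and each of the others is a constant times $L$.
\end{proof}

\begin{proof}[Proof of (\ref{eq:center})]
Integrate Lemma \ref{lem:mean} over $|\xi|\le\log^2M$ as in (\ref{eq:contour}). The term
$\bar u(x_0)$ gives $e^{TL^2\kappa\Delta}\bar f(x_0)$, which is
$L^{-d}\sum_z\bar f(z)k_T(0,z/L)+O(L^{-2})$ by the cosine series. This equals
$H(0)+O(KL^{-2})=e^{-1}+O(KL^{-2})$. To see this, use the midpoint rule on the unit cubes
where $\ff(\cdot/L)$ is constant, and note that the other cubes have centers in $\NN$.
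So (\ref{eq:mean}) becomes
\[
\E\tau^0=a_ML^2+b_ML+O(\log^CM)\qquad(M/4\le L\le M),
\]
where $a_M\to T$. Let $M$ be a power of $2$. Compare the formulas for $M$ and $2M$ at
the two points $L=M/2$ and $L=M$. This gives
\[
|a_{2M}-a_M|\le M^{-2}\log^CM,\qquad |b_{2M}-b_M|\le M^{-1}\log^CM .
\]
Hence $b_M$ has a limit $b$ along powers of $2$, and $\E\tau^0=TL^2+bL+O(\log^CL)$.
Since $L=2n+1$, this is (\ref{eq:center}) with $\alpha=4T$ and $\beta=4T+2b$. The proof
of Theorem \ref{thm:main} is complete.
\end{proof}

\section{Further remarks}\label{sec:remarks}

\subsection{The expected mixing time}

The maximum in (\ref{eq:limit}) has a positive mean, so the competition between the
diagonals is visible in the expectation. In dimension three, for example,
\[
\E\,\tau_1(\C_3(n))=\alpha n^2+\beta n+c\sqrt n+o(\sqrt n),\qquad c>0 .
\]
For $d\ge4$ we get $\E\,\tau_1(\C_d(n))=\alpha n^2+\beta n+O(\log^Cn)$.

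\subsection{Open questions}

\begin{enumerate}
\item For $d\le3$ one may replace $t_n$ in (\ref{eq:limit}) by $\alpha n^2+\beta n$. For
$d\ge4$ the error term in (\ref{eq:center}) is larger than the fluctuations, and we have
not identified it. We expect the faces of codimension two to produce a term
$c\log n$. Is $t_n=\alpha n^2+\beta n+c\log n+O(1)$?

\item We know little about $W$ beyond its existence. Dangling paths near the corner
suggest that its upper tail is $\exp(-\Theta(\sqrt x))$. Is this so?
\end{enumerate}

\end{document}
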